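\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\e{\mathbf{e}}
\def\M{\mathbf{M}}
\def\NN{\mathbf{N}}
\def\D{\mathcal{D}}
\def\C{\mathcal{C}}
\def\dd{\,\mathrm{d}}
\def\card{\operatorname{card}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Integral Currents of General Codimension in Infinite Dimensions and Plateau's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we solve Plateau's problem for oriented surfaces of infinite dimension and of any codimension, finite or infinite, in Gaussian spaces. Area may be measured in the metric of $\ell^2$ or in the Cameron--Martin metric. For this purpose we extend the Federer--Fleming theory of integral currents to such surfaces. We show that if a countable union of oriented $C^1$ pieces has a boundary of finite mass, then this boundary is again such a union. We also prove isoperimetric inequalities, with the best constant in Wiener space. The compactness theorem holds precisely when the variances tend to zero. Surfaces of least area exist even when it fails, as it does in Wiener space.
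\end{abstract}

\tableofcontents

\section{Introduction}

In Euclidean space, Stokes' formula plays two roles. For a smooth surface it is a theorem, while for a rough one it defines the boundary. The second point of view leads to the integral currents of Federer and Fleming \cite{FF}. Their theory consists of four basic results: the rectifiability of boundaries, the compactness theorem, the isoperimetric inequality, and the existence of a surface of least area with a given boundary (Plateau's problem). It is through these results that the surface integral becomes a tool of the calculus of variations.

For surfaces of infinite dimension the classical proofs are not available. They use cubical grids, covering theorems and densities, all of which depend on the dimension. Even the smooth theory is recent. Wang, Yu and Zhang \cite{WYZ} constructed Gaussian surface measures and orientations on $C^1$ surfaces in $\ell^2$ whose dimension and codimension may both be infinite, and proved a Stokes formula for regions with regular boundary. One may then ask whether such surfaces support a Federer--Fleming theory. The earlier work related to this question falls into three groups.

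\begin{itemize}
\item
Surfaces of \emph{finite dimension} in an infinite-dimensional space are covered by the metric currents of Ambrosio and Kirchheim \cite{AK}. Plateau's problem for them was solved in Hilbert spaces and dual Banach spaces in \cite{AK}, by Ambrosio and Schmidt \cite{AS} and by Wenger \cite{Wen14}. Fang \cite{Fang} studied Reifenberg's formulation in Hilbert space. These theories are built on finite-dimensional Hausdorff measures.

\item
In \emph{codimension one} there is the theory of sets of finite Gaussian perimeter; see Fukushima--Hino \cite{FH} and Hino \cite{Hin} for the Cameron--Martin metric, and Ambrosio--Da Prato--Pallara \cite{ADP} for the Hilbert metric. Ambrosio, Miranda and Pallara \cite{AMP} covered the boundary of such a set by graphs of Sobolev functions. Bounded perimeter does not give compactness in Wiener space (see Goldman--Novaga \cite{GN}). For minimization problems one can often avoid this difficulty by passing from sets to functions and returning by the coarea formula. This device is not available in higher codimension, where real multiplicities may give a strictly smaller minimum than integer ones \cite{You}.

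\item
For \emph{regular surfaces of finite codimension}, surface measures and integral formulas were developed by Goodman \cite{Goo} (for hypersurfaces), Ramer \cite{Ram}, Airault--Malliavin \cite{AM} and Feyel--de La Pradelle \cite{FL}, among others. Like \cite{WYZ}, these works integrate over a given surface, and do not produce surfaces by minimization.
\end{itemize}

As far as we know, none of the four results has been established for surfaces of infinite dimension and codimension at least two. We prove them here in every codimension.

We put Gaussian weights, with bounded standard deviations $a_i$, on an infinite set $G$ of coordinates, and measure lengths in the $\ell^2$-norm. The choice $a_i=1$ gives Wiener space with its Cameron--Martin metric, and a summable sequence $a_i$ gives the geometry of \cite{WYZ}. The dimension of a surface is replaced by an integer $k$, its index relative to $\R^G$. A rectifiable current is a countable sum of pieces of $C^1$ graphs with integer multiplicities, and its mass $\M$ is its Gaussian area. The results are as follows.

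\begin{itemize}
\item[(1)] If a rectifiable current has a boundary of finite mass, then this boundary is rectifiable (Theorem~\ref{stokes}). Such currents are called integral.
\item[(2)] The compactness theorem for integral currents holds if $a_i\to0$, and fails otherwise (Theorem~\ref{compact} and Example~\ref{fail}).
\item[(3)] For \emph{every} bounded sequence $a_i$, the boundary of any integral current is spanned by an integral current of least mass (Theorem~\ref{plateau}). This is our main theorem.
\item[(4)] Every integral cycle $B$ of nonzero index is a boundary, and satisfies an isoperimetric inequality (Theorem~\ref{iso}). In Wiener space a least-mass filling $S$ satisfies $\M(S)\le\sqrt{\pi/2}\,\M(B)$, and this is sharp in each codimension.
\end{itemize}

The proofs start from an idea of Jerrard--Soner \cite{JS}, White \cite{Whi} and Ambrosio--Kirchheim \cite{AK}: the zero-dimensional slices of a current form a map of bounded variation, and they detect rectifiability. Two further arguments are needed in infinite dimensions.

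The first replaces the maximal function, which is normally used to pass from bounded variation to Lipschitz graphs. Gaussian Lusin-type theorems for real functions with gradient in $L^p$, $p>1$, or in $L\log L$ were proved in \cite{ABT,Sha}. We need one for Hilbert-valued maps of bounded variation, with a bound on the Hilbert--Schmidt norm of the derivative. We obtain it by projecting onto a gradient constraint, as in the elastic-plastic torsion problem \cite{BS}. The estimate behind it is in the spirit of the $BV$ bounds for projections in \cite{DMSV}.

The second deals with the lack of compactness. A minimizing sequence may oscillate in coordinates whose indices tend to infinity, and its weak limit may then have fractional multiplicity. We freeze the remote coordinates at random values. On average this does not increase the mass, and it changes the boundary very little. If the frozen block begins at the right place, then a positive proportion of the frozen currents form a precompact family.

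Two limitations should be stated. Our minimizers are countable unions of $C^1$ pieces, and we prove no further interior regularity. Also, in infinite codimension we keep only finitely many of the Gaussian factors that \cite{WYZ} attaches to the normal coordinates; Remark~\ref{compare} gives the reason.

Section~2 contains the notation and the facts on maps of bounded variation. Currents are defined in Section~3, and their structure is determined in Section~4. Section~5 treats boundaries and Section~6 treats compactness. Plateau's problem and the isoperimetric inequalities occupy Section~7.

\section{Preliminaries}

\subsection{Notation}

Write $[n]\triangleq\{1,\dots,n\}$ and $(n,N]\triangleq[N]\setminus[n]$. For $A\subset\N$, let $P_Ax=x_A$ be the coordinate projection. The symbol $|\cdot|$ denotes the $\ell^2$-norm of a vector and the Hilbert--Schmidt norm of an operator. A map is \emph{cylindrical} if it depends on finitely many coordinates and has finitely many nonzero components.

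We fix an infinite set $G\subset\N$ and numbers $a_i>0$, $i\in G$, with $a\triangleq\sup_ia_i<\infty$. Let $g_i$ be the density of the normal law $N(0,a_i^2)$ for $i\in G$, and let $g_i\equiv1$ for $i\notin G$. Put
\[
X\triangleq\R^G\times\ell^2(\N\setminus G),\qquad
\delta_i\phi\triangleq g_i(x_i)^{-1}\,\partial_i\big(g_i(x_i)\phi\big).
\]
For $k\in\Z$, let $\Gamma_k$ be the countable family of sets $I\subset\N$ such that $I\triangle G$ is finite and $\card(I\setminus G)-\card(G\setminus I)=k$. For $I\in\Gamma_k$, set
\[
K_I\triangleq\ell^2(\N\setminus I),\qquad
\gamma_I\triangleq\bigotimes_{i\in I}g_i(x_i)\dd x_i,\qquad
w_I(x)\triangleq\prod_{i\in G\setminus I}g_i(x_i).
\]
Then $X=\R^I\times K_I$, and we write $x=(y,v)$ accordingly. The weight $w_I$ depends only on $v$, and has a positive lower bound on each ball of $K_I$. Let $\eta_I\le1$ be the standard Gaussian density in the finitely many variables indexed by $I\setminus G$. Then $\widetilde\gamma_I\triangleq\eta_I\gamma_I$ is a Gaussian probability measure equivalent to $\gamma_I$.

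If $G=\N$, the index $k=-h$ will correspond to codimension $h$. If moreover $a_i=1$, then $X$ is an abstract Wiener space written in an orthonormal basis of its Cameron--Martin space. If $\N\setminus G$ is infinite, all our surfaces have infinite dimension and infinite codimension.

\subsection{Maps of bounded variation}

In the remainder of this section, $\gamma$ is any product of centered Gaussian measures on $\R^I$, $I\subset\N$, with bounded standard deviations $a_i>0$. We let $\delta_i=\partial_i-a_i^{-2}x_i$ and $K=\ell^2(J)$ for some $J\subset\N$. The norm of $L^q(\gamma;K)$ is $\|\cdot\|_q$. Integration in the variables indexed by $A$ is denoted by $E_A$, and $E_{>n}\triangleq E_{I\setminus[n]}$.

\begin{definition}
A test field is a family $(\varphi_i)_{i\in I\cap[n]}$, for some $n$, of smooth compactly supported cylindrical maps $\R^{I\cap[n]}\to K$ with $\sum_i|\varphi_i|^2\le1$. For $u\in L^1(\gamma;K)$ and $A\subset\N$, set
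\[
V_A(u)\triangleq\sup_\varphi\sum_{i\in A\cap I\cap[n]}\int\langle u,\delta_i\varphi_i\rangle\dd\gamma,\qquad V(u)\triangleq V_\N(u).
\]
For a finite signed measure $m$, define $V_A(m)$ by replacing $u\dd\gamma$ with $\mathrm{d}m$.
\end{definition}

By cutting off in additional variables, one may restrict the supremum to large $n$. We use three standard facts.

\begin{itemize}
\item[(V1)] $V_A$ is lower semicontinuous in $L^1$, and equals $\int|(\partial_iu)_{i\in A}|\dd\gamma$ for Lipschitz cylindrical $u$. Each $u\in L^q$, $q\in\{1,2\}$, is the $L^q$-limit of smooth cylindrical maps $u_j$, compactly supported in their variables, with $V_A(u_j)\to V_A(u)$. Indeed, $E_{>n}$ and the coordinate projections of $K$ do not increase $V_A$, and in finite dimensions one cuts off and mollifies. Consequently, composition with the nearest point retraction onto a centered ball does not increase $V$.

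\item[(V2)] For disjoint sets $A_l$ we have $\sum_lV_{A_l}^2\le V^2$, for maps as well as for measures. To see this, combine test fields for the $A_l$ with coefficients $c_l$ satisfying $\sum c_l^2=1$.

\item[(V3)] For real $u$ we have $\|u-E_Au\|_1\le2\big(\sup_{i\in A}a_i\big)V_A(u)$. This is the Maurey--Pisier inequality \cite{Pis}, applied in the variables indexed by $A$ and extended by (V1).
\end{itemize}

\begin{lemma}\label{bv}
$(1)$ A finite signed measure $m$ with $V(m)<\infty$ is absolutely continuous with respect to $\gamma$.

$(2)$ Let $u^m$ be real functions with $\sup_m(\|u^m\|_1+V(u^m))<\infty$ and
\[
\inf_n\limsup_{m\to\infty}\|u^m-E_{>n}u^m\|_1=0 .
\]
Then $\{u^m\}$ is precompact in $L^1(\gamma)$.
\end{lemma}

\begin{proof}
(1) Divide the marginal of $m$ on $\R^{I\cap[n]}$ by the Gaussian density. The result is a distribution whose gradient is a measure, so it is a function $u_n$. For $N>n$ we have $u_n=E_{(n,N]}u_N$, and (V3) gives $\|u_N-u_n\|_1\le CV_{(n,N]}(m)$. By (V2), $\{u_n\}$ is a Cauchy sequence in $L^1$. If $u$ is its limit, then $u\gamma$ and $m$ have the same finite-dimensional marginals.

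(2) It suffices to show that $\{E_{>n}u^m\}_m$ is precompact for each $n$. It is precompact in $L^1_{\rm loc}$ by Rellich's theorem. Integrating $|u|$ by parts against $x_i(1+x_i^2)^{-1/2}$ and using (V1), we get $\int|x_i||u|\dd\gamma\le C(\|u\|_1+V(u))$. This controls the tails uniformly.
\end{proof}

\subsection{A Lusin-type theorem for Hilbert-valued maps}

For $\lambda>0$, consider the closure in $L^2(\gamma;K)$ of the convex set of Lipschitz cylindrical maps $v$ with $|Dv|\le\lambda$ a.e. Let $\Pi_\lambda$ be the nearest point projection onto it.

\begin{lemma}\label{trunc}
For every $u\in L^2(\gamma;K)$, we have $\gamma(\{u\ne\Pi_\lambda u\})\le V(u)/\lambda$.
\end{lemma}

\begin{proof}
The map $\Pi_\lambda$ is continuous, and $w\mapsto\gamma(\{w\neq0\})$ is lower semicontinuous on $L^2$. By (V1), we may assume $u\in C_c^\infty(\R^n;\R^p)$. Conditional expectations and coordinate projections preserve the constraint. Hence $\Pi_\lambda u$ is the nearest point to $u$ among the maps $h:\R^n\to\R^p$ with $|Dh|\le\lambda$, and we work on $\R^n$.

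For $Y=(Y_i)_{i\le n}$ with values $Y_i\in\R^p$, put $D^*Y\triangleq-\sum_i\delta_iY_i$. Two integrations by parts and a density argument give, for $Y,Z\in W^{1,2}(\gamma)$,
\begin{equation}\label{bochner}
\int D^*Y\cdot D^*Z\dd\gamma=\int\Big(\sum_{i,j}\partial_jY_i\cdot\partial_iZ_j+\sum_ia_i^{-2}Y_i\cdot Z_i\Big)\dd\gamma .
\end{equation}

\emph{Step 1: penalization.} Choose a smooth nondecreasing function $\rho$ which vanishes on $[0,\lambda]$, is positive on $(\lambda,\infty)$ and equals $1$ on $[2\lambda,\infty)$. For $\epsilon>0$, put $\alpha\triangleq\epsilon+\epsilon^{-1}\rho$ and $\Phi(s)\triangleq\int_0^s\alpha(t)t\dd t$. The Hessian of $A\mapsto\Phi(|A|)$ lies between $\epsilon$ and some $C_\epsilon$. Let $v=v_\epsilon$ minimize
\[
\int\Big(\tfrac12|v-u|^2+\Phi(|Dv|)\Big)\dd\gamma
\]
in $W^{1,2}(\gamma;\R^p)$. With $s\triangleq|Dv|$ and $Y\triangleq\alpha(s)Dv$, we have $u-v=D^*Y$. Difference quotients give $v\in W^{2,2}_{\rm loc}$. Test the differentiated equation $\partial_j(u-v)=D^*\partial_jY+a_j^{-2}Y_j$ with $\chi^2\partial_jv$, where $\chi$ is a cutoff with $|\chi|,|\nabla\chi|\le1$. This gives
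\[
\epsilon\|\chi D^2v\|_2^2\le\|Du\|_2\|Dv\|_2+2C_\epsilon\|\chi D^2v\|_2\|Dv\|_2 .
\]
Letting $\chi\uparrow1$, we see that $Dv,Y\in W^{1,2}(\gamma)$.

\emph{Step 2: two estimates.} Let $Z\triangleq\beta(s)Dv$, where $\beta=1$ or $\beta(s)=(s^2+\tau^2)^{-1/2}$ with $\tau>0$. The left side of \eqref{bochner} equals $\int\langle Du-Dv,Z\rangle\dd\gamma$. Since $s\,\partial_is=\sum_j\partial_jv\cdot\partial_i\partial_jv$, we have a.e.
\[
\sum_{i,j}\partial_jY_i\cdot\partial_iZ_j
=\alpha\beta|D^2v|^2+(\alpha\beta'+\alpha'\beta)\,s|\nabla s|^2+\alpha'\beta'\,|Dv\,\nabla s|^2 .
\]
Here $|D^2v|\ge|\nabla s|$, $|Dv\,\nabla s|\le s|\nabla s|$ and $\alpha'\beta'\le0$. So the right side is at least $(\alpha+s\alpha')(\beta+s\beta')|\nabla s|^2$, which is nonnegative. Taking the second choice of $\beta$ and letting $\tau\to0$, we obtain
\begin{equation}\label{l1}
\|Dv\|_1\le\|Du\|_1=V(u).
\end{equation}
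Next take $\beta=1$, and use $\alpha\ge\epsilon$ together with \eqref{bochner} for the pair $(Dv,Dv)$. This gives $\epsilon\|D^*Dv\|_2^2\le\int\langle Du-Dv,Dv\rangle\dd\gamma$. Therefore
\begin{equation}\label{l2}
\|Dv\|_2\le\|Du\|_2,\qquad\|\epsilon D^*Dv\|_2\le\sqrt\epsilon\,\|Du\|_2 .
\end{equation}

\emph{Step 3: the limit.} The Sobolev field $\rho(s)Dv$ vanishes on $\{s\le\lambda\}$, and so do its derivatives a.e. on that set. Thus $u-v=\epsilon D^*Dv$ a.e. on $\{s\le\lambda\}$. By \eqref{l1} and \eqref{l2}, for each $t>0$,
\begin{equation}\label{meas}
\limsup_{\epsilon\to0}\gamma(\{|u-v_\epsilon|>t\})\le V(u)/\lambda .
\end{equation}
If $|Dh|\le\lambda$, minimality gives
\[
\tfrac12\|v_\epsilon-u\|_2^2+\epsilon^{-1}\int\!\!\int_0^{|Dv_\epsilon|}\rho(t)t\dd t\dd\gamma\le\tfrac12\|h-u\|_2^2+\tfrac12\epsilon\lambda^2 .
\]
Along a sequence $\epsilon\to0$, the maps $v_\epsilon$ converge weakly in $W^{1,2}(\gamma)$, and hence in measure. By weak lower semicontinuity, their limit $v_0$ satisfies $|Dv_0|\le\lambda$ and $\|v_0-u\|_2\le\|h-u\|_2$ for all such $h$. So $v_0=\Pi_\lambda u$, and the lemma follows from \eqref{meas}.
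\end{proof}

\begin{definition}
Let $\C^1(\R^I;K)$ be the completion, in the norm $\sup|f|+\sup|Df|$, of the smooth cylindrical maps for which this norm is finite.
\end{definition}

For such $f$, both $f$ and the Hilbert--Schmidt valued map $Df$ are continuous on $\R^I$. Each map $f(y+\cdot)$ is continuously Fr\'echet differentiable on $\ell^2(I)$.

\begin{proposition}\label{lusin}
Let $u\in L^1(\gamma;K)$ and $V(u)<\infty$. For every $\epsilon>0$ there is $f\in\C^1(\R^I;K)$ with $\gamma(\{u\ne f\})\le2\epsilon$.
\end{proposition}

\begin{proof}
Write $[r]\triangleq\|r\|_1+V(r)$ for a map $r$. Given $r$ and $\lambda$, let $R$ be the retraction of $K$ onto the centered ball of radius $\lambda$, and set $v\triangleq R\,\Pi_\lambda Rr$. By Lemma~\ref{trunc}, $\gamma(\{v\ne r\})\le[r]/\lambda$. By mollification, $v$ is an $L^2$-limit of smooth cylindrical maps $h$ with $|h|\le\lambda$ and $|Dh|\le\lambda$. By Mazur's lemma we may assume that their derivatives converge in $L^2$ as well. Then (V1) shows that $[v-h]$ can be made arbitrarily small.

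Put $r_0=u$, choose $\lambda_0>[u]/\epsilon$, and let $\lambda_j=2^{-j}$ for $j\ge1$. Apply the construction to $(r_j,\lambda_j)$, obtaining $v_j$. Choose $h_j$ so that $r_{j+1}\triangleq v_j-h_j$ satisfies $[r_{j+1}]\le\epsilon2^{-j-1}\lambda_{j+1}$. Outside a set of measure at most $2\epsilon$, we have $v_j=r_j$ for all $j$, and therefore $u=h_0+\dots+h_j+r_{j+1}$. Since $r_j\to0$ in $L^1$, the map $f\triangleq\sum_jh_j\in\C^1(\R^I;K)$ has the required property.
\end{proof}

\section{Currents of General Codimension}

Let $\Lambda_k\triangleq\ell^2(\Gamma_k)$. We regard its basis vector $\e_I$ as the wedge product of the $\e_i$, $i\in I$, in increasing order. Write $J+i$ for $J\cup\{i\}$ and $I-i$ for $I\setminus\{i\}$. For $i\notin J$, put $\varepsilon(i,J)\triangleq(-1)^{\card\{j\in J:\,j<i\}}$. The interior product $\iota_z:\Lambda_k\to\Lambda_{k-1}$ with $z\in\ell^2$ is
\[
(\iota_z\zeta)_J\triangleq\sum_{i\notin J}\varepsilon(i,J)\,z_i\,\zeta_{J+i}.
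\]
The usual identity $\iota_z^*\iota_z+\iota_z\iota_z^*=|z|^2$ gives $|\iota_z\zeta|\le|z||\zeta|$.

Let $I\in\Gamma_k$, and let $A:\ell^2(I)\to K_I$ be a Hilbert--Schmidt operator. Define $\xi(A)=\bigwedge_{i\in I}(\e_i+A\e_i)$ by
\[
\xi_J(A)\triangleq\det\big(\langle\e_i+A\e_i,\e_j\rangle\big)_{i\in I\cap[n],\,j\in J\cap[n]},\qquad J\in\Gamma_k,\quad I\triangle J\subset[n].
\]
This is independent of $n$. Up to sign, it is the minor of $A$ with rows $J\setminus I$ and columns $I\setminus J$. Hence $\xi_I(A)=1$ and, by the Cauchy--Binet formula, $|\xi(A)|^2=\det(1+A^*A)\le e^{|A|^2}$.

\begin{lemma}\label{alg}
If $\zeta\in\Lambda_k$ and $\iota_{\e_j-A^*\e_j}\zeta=0$ for all $j\notin I$, then $\zeta=\zeta_I\,\xi(A)$.
\end{lemma}

\begin{proof}
Each component of these equations involves only finitely many indices. Since $\e_j-A^*\e_j$ is orthogonal to every $\e_i+A\e_i$, finite-dimensional exterior algebra shows that $\xi(A)$ is a solution. We may therefore assume $\zeta_I=0$. If $J\ne I$, choose $j\in J\setminus I$. The component $J-j$ of the $j$-th equation expresses $\zeta_J$ as a combination of the $\zeta_{J-j+i}$, $i\in I\setminus J$. Induction on $\card(J\setminus I)$ gives $\zeta=0$.
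\end{proof}

Let $\D_J$ be the linear span of the functions $\phi(x_A)$, where $A\supset J\triangle G$ is finite and $\phi\in C_c^\infty(\R^A)$. These functions determine finite measures on $X$. If $\phi\in\D_J$ and $i\notin J$, then $\delta_i\phi\in\D_{J+i}$, and $\delta_i\phi=0$ for all but finitely many such $i$.

\begin{definition}
A current of index $k$ is a $\Lambda_k$-valued Borel measure $T=(T_I)=\vec T\,\|T\|$ on $X$, where $|\vec T|=1$, whose mass $\M(T)\triangleq\|T\|(X)$ is finite. A current $B$ of index $k-1$ is the boundary $\partial T$ of $T$ if
\begin{equation}\label{GG}
\int\phi\dd B_J=\sum_{i\notin J}\varepsilon(i,J)\int\delta_i\phi\dd T_{J+i},\qquad J\in\Gamma_{k-1},\quad\phi\in\D_J .
\end{equation}
In this case $T$ is called normal, and $\NN(T)\triangleq\M(T)+\M(\partial T)$. If $\partial T=0$, then $T$ is called a cycle.
\end{definition}

Since the $\delta_i$ commute, every boundary is a cycle. For $T$, $B$, $J$, $\phi$ as above and $\psi\in\C^1(\R^\N;\R)$, we have the product rule
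\begin{equation}\label{prod}
\int\phi\psi\dd B_J=\sum_{i\notin J}\varepsilon(i,J)\int\psi\,\delta_i\phi\dd T_{J+i}+\int\phi\,(\iota_{\nabla\psi}\vec T)_J\dd\|T\| .
\end{equation}
For smooth cylindrical $\psi$ this follows from \eqref{GG} by a cutoff, and the general case follows by uniform approximation.

\begin{definition}\label{rect}
Let $I\in\Gamma_k$ and $f\in\C^1(\R^I;K_I)$, and put $F(y)\triangleq(y,f(y))$. The surface measure of the graph of $f$ is
\[
\sigma_f\triangleq F_\#\big(|\xi(Df)|\,(w_I\circ F)\,\gamma_I\big),
\]
and its orientation is $\mathbf n^f\triangleq\xi(Df)/|\xi(Df)|$. For an integer-valued $\theta\in L^1(\sigma_f)$, the current $[f,\theta]\triangleq\theta\,\mathbf n^f\sigma_f$ is called a $C^1$ piece. A current is rectifiable if it is a countable sum of $C^1$ pieces, possibly over different sets $I$, with summable masses. A normal current $T$ is integral if $T$ and $\partial T$ are rectifiable.
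\end{definition}

\begin{remark}\label{compare}
Suppose that $\sum a_i<\infty$. Then $\sigma_f$ is concentrated on $\ell^2$, where the graph of $f$ is a $C^1$ surface in the sense of \cite{WYZ}. Moreover, $|\xi(Df)|$ and $\mathbf n^f$ are the factor $n_I$ and the field $\mathbf n^S$ of that paper. If $G=\N$, then $\sigma_f$ is its surface measure, and \eqref{GG} is its Gauss--Green formula \cite[Theorem 6.1]{WYZ}, with the opposite convention for the orientation of boundaries.

In infinite codimension the measure of \cite{WYZ} is $\sigma_f$ multiplied by an infinite product of Gaussian densities in the coordinates outside $G$. This product takes arbitrarily small values in every ball, as one sees by moving a single remote coordinate by a fixed small amount. Its lower semicontinuous envelope is therefore zero, which makes it unsuitable for minimization. Any finite number of its factors can be retained by enlarging $G$.
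\end{remark}

We shall take limits in the compact metrizable space $\widehat X\triangleq(\R\cup\{\infty\})^\N$, of which $X$ is a Borel subset. Let $\widehat X_J$ be the open set on which the coordinates indexed by $J\triangle G$ are finite. The functions in $\D_J$ extend continuously to $\widehat X$ and vanish outside $\widehat X_J$.

\begin{lemma}\label{restrict}
If vector measures $\widehat T$ and $\widehat B$ of finite mass on $\widehat X$ satisfy \eqref{GG}, then so do their restrictions to $X$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ near $0$. Replace $\phi$ in \eqref{GG} by $\phi\psi$, where
\[
\psi(x)\triangleq\chi\big(|x_{[n]\setminus G}|/R\big)\prod_{i\in J\cap G\cap[n]}\chi(x_i/R').
\]
Only derivatives with $i\notin J$ occur, so the last product is not differentiated. The first factor has gradient at most $C/R$. By the Cauchy--Schwarz inequality, the terms containing derivatives of $\psi$ contribute at most $C\sup|\phi|\,\M(\widehat T)/R$. Now let $R'\to\infty$, $n\to\infty$ and $R\to\infty$, in this order. Then $\psi$ tends to the indicator of $X$ at every point of $\widehat X_J$.
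\end{proof}

\section{Slices and the Structure of Integral Currents}

Let $T$ be a current of index $k$, and let $I\in\Gamma_k$. We say that $T$ has the \emph{slices} $\nu_y=\nu_y^I$, $y\in\R^I$, if $w_I\nu_y$ is a measurable family of finite signed measures on $K_I$, with $\gamma_I$-integrable total variation, and
\begin{equation}\label{slice}
\int\phi\dd T_I=\int_{\R^I}\int_{K_I}\phi(y,v)\,w_I(v)\dd\nu_y(v)\dd\gamma_I(y)
\end{equation}
for all bounded Borel functions $\phi$. The slices are unique up to a null set of $y$. Call a smooth map $\Psi:K_I\to K$ \emph{admissible} if it is bounded, its derivative is bounded in operator norm, and it vanishes when $|v_{G\setminus I}|$ is large. Put
\[
u_\Psi(T)(y)\triangleq\int\Psi\,w_I\dd\nu_y .
\]
Norms and variations of maps on $\R^I$ will always refer to $\widetilde\gamma_I$.

\begin{lemma}\label{slicebv}
A normal current $T$ has slices for every $I\in\Gamma_k$. For admissible $\Psi$,
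\[
\|u_\Psi(T)\|_1+V(u_\Psi(T))\le C_{I,\Psi}\,\NN(T).
\]
\end{lemma}

\begin{proof}
Let $(\varphi_i)_{i\in I\cap[n]}$ be a test field, with $I\triangle G\subset[n]$, and put $\varphi_i'\triangleq\eta_I\varphi_i$. Suppose first that $\Psi$ is cylindrical. By \eqref{prod} we may use $\langle\varphi_i'(y),\Psi(v)\rangle$ in \eqref{GG} with $J=I-i$. This gives
\[
\int\langle\delta_i\varphi_i',\Psi\rangle\dd T_I=\pm\int\langle\varphi_i',\Psi\rangle\dd(\partial T)_{I-i}+\sum_{j\notin I}\pm\int\langle\varphi_i',\delta_j\Psi\rangle\dd T_{I-i+j}.
\]
The sets $I-i$ are distinct, and so are the sets $I-i+j$. Let $\delta\Psi$ be the operator with columns $\delta_j\Psi$, $j\notin I$. Summing over $i$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{bvest}
\sum_i\int\langle\delta_i\varphi_i',\Psi\rangle\dd T_I\le\sup|\Psi|\,\M(\partial T)+\sup\|\delta\Psi\|_{\rm op}\,\M(T).
\end{equation}
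For general admissible $\Psi$, apply this to $P_{[N]}\circ\Psi\circ P_{[N]}$ and let $N\to\infty$.

Note that $\delta_i\varphi_i'=\eta_I\widetilde\delta_i\varphi_i$, where $\widetilde\delta_i$ is the operator associated with $\widetilde\gamma_I$. For real $\Psi$, \eqref{bvest} and Lemma~\ref{bv}(1) thus show that $\eta_I\,(P_I)_\#(\Psi T_I)$ is absolutely continuous. Since $\Psi$ is arbitrary, $|T_I|(E\times K_I)=0$ for each null set $E$. The disintegration theorem now gives \eqref{slice}, and \eqref{bvest} is the required bound on $V$. The bound on the $L^1$-norm is clear.
\end{proof}

\begin{definition}
A measure is integer atomic if it is a countable combination of point masses with integer coefficients. A current has integer slices if, for every $I\in\Gamma_k$, it has slices and almost all of them are integer atomic.
\end{definition}

Since $w_I\nu_y$ is finite, such a slice has finitely many atoms in each set $\{|v_{G\setminus I}|\le R\}$.

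\begin{lemma}\label{area}
Every rectifiable current has integer slices.
\end{lemma}

\begin{proof}
The masses of the pieces are summable, so it suffices to treat one piece $[f,\theta]$ over $I$. Let $J\in\Gamma_k$ and fix $y_{I\cap J}$. The $C^1$ map $y_{I\setminus J}\mapsto f(y)_{J\setminus I}$ acts between spaces of the same finite dimension, and has Jacobian $|\xi_J(Df)|$. Also, $w_I\prod_{i\in I\setminus J}g_i=w_J\prod_{j\in J\setminus I}g_j$. The area formula and Fubini's theorem give
\[
\int\phi\dd[f,\theta]_J=\int_{\R^J}\ \sum_{x\in F(\R^I),\ x_J=z}\phi(x)\,w_J(x)\,\theta(x)\operatorname{sgn}\mathbf n_J^f(x)\dd\gamma_J(z),
\]
which has the form \eqref{slice}.
\end{proof}

\begin{theorem}[Structure theorem]\label{structure}
A normal current $T$ with integer slices is rectifiable. More precisely, $T=\sum_\alpha[f_\alpha,\theta_\alpha]$, where the pieces are concentrated on disjoint Borel sets. In particular, $\|T\|=\sum_\alpha|\theta_\alpha|\sigma_{f_\alpha}$.
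\end{theorem}

\begin{proof}
\emph{Step 1: covering by graphs.} Fix $I\in\Gamma_k$. For each $p$ in a countable dense subset of $K_I$ and each rational $r>0$, take a smooth function $\chi$ of $|v-p|^2$ which equals $1$ on $B_r(p)$ and vanishes outside $B_{2r}(p)$. The map $\Psi(v)=\chi(v)v/w_I(v)$ is admissible. By Lemma~\ref{slicebv},
\[
u_\chi(y)\triangleq\int\chi(v)\,v\dd\nu_y(v)\in K_I
\]
has finite variation. For a.e.\ $y$ the atoms of $\nu_y$ are isolated. Hence each of them equals $u_\chi(y)/q$ for some $\chi$ and some $q\in\Z\setminus\{0\}$. By Proposition~\ref{lusin}, the graph of $u_\chi/q$ is covered, outside a null set of $y$, by countably many graphs of class $\C^1$. Thus $|T_I|$ is concentrated on countably many such graphs. Since $\Gamma_k$ is countable, $\|T\|$ is concentrated on countably many disjoint Borel sets, each contained in one graph.

\emph{Step 2: tangency.} Let $E$ be one of these sets, contained in the graph of $f$ over $I$. For $j\notin I$, put $h(x)\triangleq x_j-f_j(x_I)$. Choose $\kappa\in C_c^\infty(\R)$ with $\kappa'(0)=1$. The functions $\psi_m\triangleq m^{-1}\kappa(mh)$ belong to $\C^1(\R^\N;\R)$ and tend to $0$ uniformly. Their gradients converge boundedly to $\mathbf 1_{\{h=0\}}\nabla h$. Passing to the limit in \eqref{prod}, we find that $\iota_{\nabla h}\vec T=0$ holds $\|T\|$-a.e.\ on $\{h=0\}$. Since $\nabla h=\e_j-(Df)^*\e_j$, Lemma~\ref{alg} gives
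\[
\vec T=\vec T_I\,\xi(Df)\qquad\|T\|\text{-a.e. on }E .
\]

\emph{Step 3: multiplicity.} By \eqref{slice}, the restriction of $T_I$ to $E$ is $\theta\,F_\#((w_I\circ F)\gamma_I)$, where $\theta(F(y))\triangleq\mathbf 1_E(F(y))\,\nu_y(\{f(y)\})$ is an integer. By Step~2, the restriction of $T$ to $E$ is $[f,\theta]$.
\end{proof}

The theorem applies, for instance, to the level sets of Malliavin calculus. Here $W^{1,h}$ denotes the Sobolev completion of the smooth cylindrical maps with bounded derivatives.

\begin{corollary}\label{level}
Let $G=\N$ and $u\in W^{1,h}(\gamma_\N;\R^h)$. For a.e.\ $t\in\R^h$ there is an integral cycle $B_t$ of codimension $h$, concentrated on $\{u=t\}$, such that
\[
\det(Du\,Du^*)^{1/2}\,\gamma_\N=\int_{\R^h}\|B_t\|\dd t .
\]
\end{corollary}

\begin{proof}
Let $\zeta\triangleq\iota_{\nabla u_1}\cdots\iota_{\nabla u_h}\e_\N$. Its components $\zeta_I$ are, up to sign, the Jacobians of $u(y,\cdot)$ on $K_I\cong\R^h$. So $|\zeta|=\det(Du\,Du^*)^{1/2}$. For a.e.\ $y$, the map $u(y,\cdot)$ is locally Sobolev, and hence approximately differentiable a.e. Apply the area formula on the set of such points \cite[3.1.8, 3.2.5]{Fed}. As in Lemma~\ref{area}, it shows that the disintegration of $\zeta\gamma_\N$ along $u$ has the form $\int B_t\dd t$, and that a.e.\ $B_t$ has integer slices.

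For $\kappa\in C_c^\infty(\R^h)$, the current $\kappa(u)\zeta\gamma_\N=\int\kappa(t)B_t\dd t$ is a cycle. For smooth cylindrical $u$ this holds because the form $u^*(\kappa\dd t)$ is closed, and in general it follows by convergence in mass. Using a countable dense family of test functions, we get $\partial B_t=0$ for a.e.\ $t$. Now apply Theorem~\ref{structure}.
\end{proof}

The displayed coarea formula characterizes the Airault--Malliavin measures \cite{AM} for a.e.\ $t$. These measures are therefore sums of graph measures of the kind used in \cite{Goo,WYZ}.

\section{Rectifiability of Boundaries and Stokes' Formula}

We first relate our currents to classical ones. Put $G_n\triangleq G\setminus[n]$ and $g^{(n)}\triangleq\prod_{i\le n}g_i$. We take $n$ so large that $d\triangleq\card(G\cap[n])+k\ge1$. For a $d$-dimensional current $\mathsf S=(\mathsf S_{I'})$ of locally finite mass in $\R^n$, let
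\[
\M_n(\mathsf S)\triangleq\int g^{(n)}\dd\|\mathsf S\| .
\]
If this is finite, define the current $S=\mathsf S\times\R^{G_n}$ of index $k$ by
\[
S_{I'\cup G_n}\triangleq(g^{(n)}\mathsf S_{I'})\otimes\gamma_{G_n},\qquad I'\subset[n],\quad\card I'=d .
\]
These measures are placed on the subspace where the remaining coordinates vanish, and all other components are zero. Clearly $\M(S)=\M_n(\mathsf S)$. If also $\M_n(\partial\mathsf S)<\infty$, then $\partial S=(\partial\mathsf S)\times\R^{G_n}$. Indeed, for $J=J'\cup G_n$ the identity \eqref{GG} is the classical definition of $\partial\mathsf S$, applied to $g^{(n)}\phi\dd x_{J'}$ after a cutoff. For every other $J$ both sides vanish, because $\int\delta_i\phi\,g_i\dd x_i=0$ for $i\in G_n\setminus J$.

We recall two classical results for a locally normal current $\mathsf S$ in $\R^n$.
\begin{itemize}
\item[(C1)] $\mathsf S$ is locally integer rectifiable if and only if almost all its zero-dimensional slices by coordinate projections are integer atomic \cite{Whi}. (This also follows from the proofs in Section~4, with $\N$ replaced by $[n]$.)
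\item[(C2)] If $\mathsf S$ is locally integer rectifiable, then so is $\partial\mathsf S$ \cite[4.2.16]{Fed}.
\end{itemize}

\begin{lemma}[Freezing the remote coordinates]\label{freeze}
To each normal current $T$ there corresponds a measurable family $T^{n,\omega}=\mathsf T^{n,\omega}\times\R^{G_n}$, defined for $\gamma_{G_n}$-a.e.\ $\omega\in\R^{G_n}$, with the following properties.
\begin{itemize}
\item[$(1)$] $\int\M(T^{n,\omega})\dd\gamma_{G_n}(\omega)\le\M(T)$.
\item[$(2)$] $\partial\mathsf T^{n,\omega}=\mathsf B^{n,\omega}$ for a.e.\ $\omega$, where $B=\partial T$.
\item[$(3)$] If $I\triangle G\subset[n]$, then for a.e.\ $(y,\omega)$ the slice of $T^{n,\omega}$ at $y\in\R^I$ is the image under $P_{[n]}$ of the slice of $T$ at $(y_{I\cap[n]},\omega)$.
\end{itemize}
In particular, if $T$ has integer slices, then so does almost every $T^{n,\omega}$.
\end{lemma}

\begin{proof}
Project the vector measure $(T_{I'\cup G_n})_{I'\subset[n]}$ to $\R^n\times\R^{G_n}$. The image has mass at most $\M(T)$. By Lemma~\ref{slicebv}, the marginal of its variation on $\R^{G_n}$ is absolutely continuous. Let $g^{(n)}\mathsf T^{n,\omega}$ be its disintegration with respect to $\gamma_{G_n}$. This gives (1). For (2), apply \eqref{GG} with $J=J'\cup G_n$ to products $\phi(x_{[n]})\psi(x_{G_n})$, where $\phi$ runs through a countable dense family; no derivative falls on $\psi$. Property (3) follows from \eqref{slice} and the uniqueness of disintegrations.
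\end{proof}

\begin{theorem}[Rectifiability of boundaries]\label{stokes}
Let $T$ be a rectifiable current of index $k$. Suppose that there is a constant $C$ such that
\[
\ell(\phi)\triangleq\sum_J\sum_{i\notin J}\varepsilon(i,J)\int\delta_i\phi_J\dd T_{J+i}\le C\sup_X\Big(\sum_J\phi_J^2\Big)^{1/2}
\]
for all finite families $\phi=(\phi_J)$, where $J\in\Gamma_{k-1}$ and $\phi_J\in\D_J$. Then $T$ is integral. Thus there are disjoint $C^1$ pieces $[f_\alpha,\theta_\alpha]$ of index $k-1$, of total mass at most $C$, for which Stokes' formula holds:
\[
\ell(\phi)=\sum_\alpha\int\theta_\alpha\,\langle\phi,\mathbf n^{f_\alpha}\rangle\dd\sigma_{f_\alpha}.
\]
\end{theorem}

\begin{proof}
By the Hahn--Banach and Riesz theorems, $\ell$ is represented by a $\Lambda_{k-1}$-valued measure on $\widehat X$ of mass at most $C$. By Lemma~\ref{restrict}, its restriction $B$ to $X$ is the boundary of $T$. Since $B$ is a cycle, it has slices $\nu_y^J$. By Theorem~\ref{structure}, it remains to show that they are integer atomic.

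By Lemmas~\ref{area} and \ref{freeze} and by (C1), almost every $\mathsf T^{n,\omega}$ is locally normal and locally integer rectifiable. By (C2) and (C1), almost every $\mathsf B^{n,\omega}$ has integer atomic slices. Fix $J$. By Lemma~\ref{freeze}(3), for a.e.\ $y$ the measure $(P_{[n]})_\#\nu^J_y$ is integer atomic for all large $n$.

The restriction of $\nu^J_y$ to $\{|v_{G\setminus J}|\le R\}$ is then a finite measure with integer values on cylinder sets. By the monotone class theorem, it has integer values on all Borel sets. A finite integer-valued measure on a Polish space is a finite integer combination of point masses. Since $R$ is arbitrary, $\nu^J_y$ is integer atomic.
\end{proof}

Combining Lemma~\ref{area} with Theorems~\ref{structure} and \ref{stokes}, we obtain the criterion used from now on.

\begin{corollary}\label{crit}
A current is integral if and only if it is normal and has integer slices.
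\end{corollary}

\section{Closure and Compactness}

For $I\in\Gamma_k$, let $\widehat K_I$ be the locally compact space of all $v\in(\R\cup\{\infty\})^{\N\setminus I}$ whose coordinates in $G\setminus I$ are finite. By the Stone--Weierstrass theorem, there is a countable family of real admissible cylindrical functions $\Psi$ which is dense in $C_0(\widehat K_I)$. Enumerate all these pairs $(I,\Psi)$ as $(I_r,\Psi_r)$, $r\in\N$. For normal currents of index $k$, put
\[
u_r(T)\triangleq u_{\Psi_r}(T),\qquad\varrho(T,T')\triangleq\sum_r2^{-r}\min\{1,\|u_r(T)-u_r(T')\|_1\}.
\]
We say that $T^m\to T$ \emph{weakly} if $\int\phi\dd T_I^m\to\int\phi\dd T_I$ for all $I\in\Gamma_k$ and $\phi\in\D_I$. We say that $\{T^m\}$ \emph{does not escape} if
\[
\lim_{R\to\infty}\sup_m\|T^m\|\big(\{|x_{\N\setminus G}|>R\}\big)=0 .
\]
This condition is vacuous when $G=\N$.

\begin{proposition}\label{closure}
Let $\{T^m\}$ be a $\varrho$-Cauchy sequence of integral currents with $\sup_m\NN(T^m)<\infty$. Then there is an integral current $T$ with $\M(T)\le\liminf_m\M(T^m)$ such that:
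\begin{itemize}
\item[$(1)$] if $\varrho(\partial T^m,B)\to0$ for some cycle $B$, then $\partial T=B$;
\item[$(2)$] if $\{T^m\}$ does not escape, then a subsequence converges weakly to $T$.
\end{itemize}
\end{proposition}

\begin{proof}
Pass to a subsequence along which the masses tend to their lower limit, each $u_r(T^m)$ converges a.e.\ and in $L^1$ to some $u_r$, and $T^m\to\widehat T$, $\partial T^m\to\widehat B$ weakly$^*$ as vector measures on $\widehat X$. The limits satisfy \eqref{GG}. Let $T$ be the restriction of $\widehat T$ to $X$. It satisfies the mass bound, and by Lemma~\ref{restrict} its boundary is the restriction of $\widehat B$.

Fix $I$. By Fatou's lemma, the function
\[
b(y)\triangleq\liminf_m\int w_I\dd|\nu_y^m|
\]
is $\gamma_I$-integrable, where $\nu^m_y$ are the slices of $T^m$. For a.e.\ $y$, take a subsequence realizing $b(y)$. On each compact subset of $\widehat K_I$, the measures $\nu_y^m$ along it are sums of a bounded number of signed unit point masses. So a further subsequence converges, against $C_c(\widehat K_I)$, to an integer atomic measure $\widehat\nu_y$ with $\int w_I\dd|\widehat\nu_y|\le b(y)$. We have $\int\Psi_rw_I\dd\widehat\nu_y=u_r(y)$ whenever $I_r=I$. These identities determine $\widehat\nu_y$, and show that it is measurable in $y$.

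Let $\phi\in\D_I$ depend only on $y$. Then $|\phi|\gamma_I\le C\widetilde\gamma_I$, so that
\[
\int\phi\Psi_r\dd\widehat T_I=\lim_m\int\phi\,u_r(T^m)\dd\gamma_I=\iint\phi\Psi_r\,w_I\dd\widehat\nu_y\dd\gamma_I(y).
\]
The products $\phi\Psi_r$ span a dense subspace of $C_0(\widehat X_I)$. Hence $\widehat T_I$ is given on $\widehat X_I$ by \eqref{slice} with $\widehat\nu_y$ in place of $\nu_y$. The slices of $T$ are therefore the restrictions of the $\widehat\nu_y$ to $K_I$, and $T$ is integral by Corollary~\ref{crit}.

In case (1), the same density argument gives $\widehat B_J=B_J$ on $\widehat X_J$, which contains $X$. In case (2), the sets $\{|x_{\N\setminus G}|>R\}$ are open in $\widehat X$, so $|x_{\N\setminus G}|<\infty$ holds $\|\widehat T\|$-a.e. Together with the representation just proved, this shows that $\widehat T_I$ has no mass on $\widehat X_I\setminus X$. Weak convergence follows.
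\end{proof}

\begin{theorem}[Compactness]\label{compact}
Suppose that $a_i\to0$ as $i\to\infty$ in $G$. Let $\{T^m\}$ be a sequence of integral currents of index $k$ which does not escape and satisfies $\sup_m\NN(T^m)<\infty$. Then a subsequence converges weakly to an integral current $T$, and $\M(T)\le\liminf_m\M(T^m)$.
\end{theorem}

\begin{proof}
Assume that the masses tend to their lower limit. For each $r$ and all large $n$, Lemma~\ref{slicebv} and (V3) give
\[
\sup_m\|u_r(T^m)-E_{>n}u_r(T^m)\|_1\le C_r\sup_{i\in G_n}a_i .
\]
By Lemma~\ref{bv}(2) and a diagonal argument, a subsequence is $\varrho$-Cauchy. Apply Proposition~\ref{closure}.
\end{proof}

\begin{example}\label{fail}
Suppose instead that $a_{i_m}\ge c>0$ along a sequence $i_m\to\infty$. Take any $I\in\Gamma_k$, and let $\theta$ be the indicator of $\{|y_i|<1\text{ for all }i\in I\setminus G\}$. The currents $T^m\triangleq[0,\theta\mathbf 1_{\{y_{i_m}>0\}}]$ are integral and do not escape. Since $g_{i_m}(0)$ is bounded, so is $\NN(T^m)$. But $T^m$ converges weakly to $\frac12[0,\theta]$, which is not rectifiable by Lemma~\ref{area}.
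\end{example}

\section{Plateau's Problem and Isoperimetric Inequalities}

From now on, $\{a_i\}$ is again an arbitrary bounded sequence. The following proposition takes the place of compactness. The current it produces need not be a limit of the given sequence.

\begin{proposition}\label{select}
Let $B$ be a cycle of index $k-1$. Let $T^m$ be integral currents of index $k$ with
\[
\sup_m\NN(T^m)<\infty,\qquad\varrho(\partial T^m,B)\to0,\qquad\M(T^m)\to\ell .
\]
Then there is an integral current $S$ with $\partial S=B$ and $\M(S)\le\ell$.
\end{proposition}

\begin{proof}
\emph{Step 1: where to freeze.} Write $u_r^m\triangleq u_r(T^m)$. By Lemma~\ref{slicebv}, $\sup_mV(u^m_r)<\infty$ for each $r$. Pass to a subsequence for which all the limits below exist, and put
\[
\beta_r(n)\triangleq\sup_{N>n}\ \lim_{m\to\infty}V_{(n,N]}(u_r^m).
\]
This is nonincreasing in $n$, and it tends to zero. Otherwise there would be $c>0$ and infinitely many disjoint intervals $A$ with $\lim_mV_A(u_r^m)>c$, contrary to (V2). By choosing the $m$-th term of a further subsequence sufficiently far out, we may assume that
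\begin{equation}\label{window}
V_{(n,m]}(u_r^m)\le\beta_r(n)+2^{-n}\qquad\text{for all }r,n\le m .
\end{equation}
For large $m$, define
\[
S^{m,\omega}\triangleq(T^m)^{m,\omega}.
\]
We regard $\omega$ as random with law $\gamma_{G_m}$, and write $\mathbb P$ and $\mathbb E$ for probability and expectation. By Lemma~\ref{freeze} and Corollary~\ref{crit}, $S^{m,\omega}$ is integral outside a null set, which we discard. Moreover,
\begin{equation}\label{mean}
\mathbb E\,\M(S^{m,\omega})\le\M(T^m),\qquad\mathbb E\,\M(\partial S^{m,\omega})\le\M(\partial T^m).
\end{equation}

\emph{Step 2: estimates for the frozen currents.} Choose $m_r\ge r$ so that $[m_r]$ contains $I_r\triangle G$ and the variables of $\Psi_r$. For $m\ge m_r$, Lemma~\ref{freeze}(3) says that $u_r(S^{m,\omega})(y)=u_r^m(y_{I_r\cap[m]},\omega)$. Put
\[
\Delta_{r,n}^m(\omega)\triangleq\|u_r(S^{m,\omega})-E_{>n}u_r(S^{m,\omega})\|_1 .
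\]
This vanishes for $n\ge m$. For $n<m$, Fubini's theorem, (V3) and \eqref{window} give
\[
\mathbb E\,\Delta^m_{r,n}=\|u_r^m-E_{(n,m]}u_r^m\|_1\le2\max\{a,1\}\,\big(\beta_r(n)+2^{-n}\big).
\]
So we can choose integers $n(r,l)$, independent of $m$, with $\mathbb E\,\Delta^m_{r,n(r,l)}\le4^{-r-l}$ for all $m\ge m_r$.

Next let $b_r\triangleq u_r(B)$, using the enumeration for index $k-1$. By Lemma~\ref{freeze}(2),(3), for fixed $r$ and large $m$,
\begin{equation}\label{bdry}
\mathbb E\,\|u_r(\partial S^{m,\omega})-b_r\|_1\le\|u_r(\partial T^m)-b_r\|_1+2\|b_r-E_{>m}b_r\|_1 .
\end{equation}
The right side tends to zero, by hypothesis and martingale convergence. Hence there are positive numbers $\epsilon_m\to0$ with $\mathbb E\,\varrho(\partial S^{m,\omega},B)\le\epsilon_m$. Define
\[
Z_m\triangleq\M(\partial S^{m,\omega})+\epsilon_m^{-1}\varrho(\partial S^{m,\omega},B)+\sum_{r:\,m_r\le m}\ \sum_{l\ge1}2^{r+l}\Delta^m_{r,n(r,l)} .
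\]
Then $\mathbb EZ_m\le C_0$ for a constant $C_0>0$, and so $\mathbb P(Z_m\le L)\ge1-C_0/L$.

\emph{Step 3: limits of frozen currents.} For $L>C_0$, put
\[
\ell_L\triangleq\liminf_{m\to\infty}\ \inf\{\M(S^{m,\omega}):\ Z_m(\omega)\le L\}.
\]
We claim that if $\ell_L<\infty$, then there is an integral current $S$ with $\partial S=B$ and $\M(S)\le\ell_L$. Along a subsequence, choose $\omega_m$ with $Z_m(\omega_m)\le L$ so that the masses of $S^m\triangleq S^{m,\omega_m}$ tend to $\ell_L$. Then $\NN(S^m)$ is bounded, $\varrho(\partial S^m,B)\le L\epsilon_m$, and $\Delta^m_{r,n(r,l)}(\omega_m)\le L2^{-r-l}$ for $m\ge m_r$. By Lemmas~\ref{slicebv} and \ref{bv}(2), a subsequence of $\{S^m\}$ is $\varrho$-Cauchy. Proposition~\ref{closure}(1) proves the claim.

\emph{Step 4: no mass is added.} Suppose that the proposition is false. By Step~3, $\ell_L>\ell$ for every $L>C_0$. Choose $\tau>0$ with $\ell_{2C_0}>\ell+\tau$, and let $L>2C_0$. For all large $m$, we have $\M(S^{m,\omega})\ge\ell$ on $\{Z_m\le L\}$. We also have $\M(S^{m,\omega})\ge\ell+\tau$ on the smaller event $\{Z_m\le2C_0\}$, whose probability is at least $1/2$. By \eqref{mean},
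\[
\M(T^m)\ge\ell\,(1-C_0/L)+\tau/2 .
\]
Letting $m\to\infty$ and then $L\to\infty$, we get $\ell\ge\ell+\tau/2$, a contradiction.
\end{proof}

\begin{theorem}[Plateau's problem]\label{plateau}
For every integral current $T_0$, of any index, there is an integral current $S$ with $\partial S=\partial T_0$ and
\[
\M(S)=\inf\{\M(T):\ T\text{ is integral and }\partial T=\partial T_0\}.
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{select} to a minimizing sequence, with $B=\partial T_0$.
\end{proof}

It remains to decide which cycles are boundaries. Index zero is exceptional. Taking $J=G$ and $\phi=1$ in \eqref{GG}, we see that the plane $\R^G$ is a cycle which is not a boundary. For $k\neq0$ and $b\ge0$, put
\[
\Theta_k(b)\triangleq
\begin{cases}
\sqrt{\pi/2}\;ab,&k<0,\ G=\N,\\
3ab,&k<0,\ G\ne\N,\\
6ab+c_k(2b)^{1+1/k},&k>0 .
\end{cases}
\]
Here $c_k$, which depends only on $k$, is a constant such that every integer rectifiable $k$-cycle of finite mass $b$ in any Euclidean space bounds an integer rectifiable current of mass at most $c_kb^{1+1/k}$; see \cite{Wen05}.

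The next lemma combines Gromov's method of random cones \cite{Gro} with the rotation used by Maurey and Pisier \cite{Pis}.

\begin{lemma}\label{cone}
Let $p\triangleq\card(G\cap[n])$ and $k\ne0$. Let $\mathsf B$ be a locally integer rectifiable cycle of dimension $p+k\ge1$ in $\R^n$, with $b\triangleq\M_n(\mathsf B)<\infty$. Then $\mathsf B=\partial\mathsf S$ for a locally integer rectifiable current $\mathsf S$ with $\M_n(\mathsf S)\le\Theta_k(b)$.
\end{lemma}

\begin{proof}
We may assume $b>0$. Write $x=(x',x'')$, where $x'\in\R^p$ consists of the coordinates in $G$. Then $g\triangleq g^{(n)}$ is a probability density in $x'$. Let $y\in\R^p$ be random with density $g$, and put
\[
H_s(x)=H(s,x)\triangleq\Big(\frac{x'-y\sin s}{\cos s},\ x''\Big),\qquad0\le s<\frac\pi2 .
\]
For $t<\pi/2$, the map $H$ is proper on $[0,t]\times\R^n$. So $\mathsf S_t\triangleq-H_\#([0,t]\times\mathsf B)$ is locally integer rectifiable, and $\partial\mathsf S_t=\mathsf B-(H_t)_\#\mathsf B$.

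Fix $s$ and $x$. Put $c\triangleq\cos s$, let $z$ be the first component of $H_s(x)$, and substitute $y=x'\sin s+cw$. The pair $(x',w)$ is a rotation of $(z,y)$. Hence
\[
g(z)g(y)\dd y=c^p\,g(x')g(w)\dd w,\qquad\partial_sH=-(w,0)/c .
\]
Let $\zeta$ be the unit simple vector orienting $\mathsf B$ at $x$. Write $\zeta=\sum_h\zeta_h$, where $\zeta_h$ consists of the components which omit exactly $h$ indices of $G\cap[n]$. The differential of $H_s$ multiplies $\zeta_h$ by $c^{h-p}$. This has two consequences.

First, $\mathbb E\,\M_n((H_t)_\#\mathsf B)\le b$, and the part of $(H_t)_\#\mathsf B$ with $h\ge1$ has expected mass at most $b\cos t$. Second, the weighted area $\mathcal A(y)$ swept out for $0\le s<\pi/2$, counted with multiplicity, satisfies
\[
\mathbb E\mathcal A=\int Q(\zeta)\,g\dd\|\mathsf B\|,\qquad
Q(\zeta)\triangleq\int_0^{\pi/2}\!\!\int\Big|w\wedge\sum_{h\ge1}c^{h-1}\zeta_h\Big|\,g(w)\dd w\dd s .
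\]

To estimate $Q$, let $q(t)\triangleq\sum_ht^h|\zeta_h|^2$. By the Cauchy--Schwarz inequality, the inner integral is at most $a\,q'(c^2)^{1/2}$. Let $\tau_j\in[0,1]$ be the eigenvalues of the compression of $P_{G\cap[n]}$ to the normal space of $\zeta$. Applying the Cauchy--Binet formula to the Hodge dual of $\zeta$, we get $q(t)=\prod_j(1-(1-t)\tau_j)$. With $\tau\triangleq\sum_j\tau_j$, it follows that $q'(t)\le\tau e^{-(\tau-1)_+(1-t)}$ on $[0,1]$. Since $\sin s\ge2s/\pi$,
\[
Q(\zeta)\le a\sqrt\tau\,\frac\pi2\,\min\Big\{1,\sqrt{\frac{\pi}{2(\tau-1)_+}}\Big\}\le a\,\frac\pi2\sqrt{1+\frac\pi2}<3a .
\]
If $G=\N$, only $h=-k$ occurs, and $|w\wedge\zeta|$ is the length of the normal component of $w$. Its mean is at most $a\mu_h$, where $\mu_h$ is the mean length of a standard Gaussian vector in $\R^h$. Thus
\[
Q(\zeta)\le a\mu_h\int_0^{\pi/2}\cos^{h-1}s\dd s=a\sqrt{\pi/2}.
\]
The last equality is immediate for $h=1,2$. Replacing $h$ by $h+2$ multiplies the two factors by $(h+1)/h$ and $h/(h+1)$.

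For a.e.\ $y$, the currents $\mathsf S_t$ converge in $\M_n$, as $t\to\pi/2$, to a locally integer rectifiable current $\mathsf S'$ with $\M_n(\mathsf S')\le\mathcal A(y)$. Put $\mathsf C\triangleq\mathsf B-\partial\mathsf S'$, the weak limit of $(H_t)_\#\mathsf B$. By Fatou's lemma, $\mathbb E\,\M_n(\mathsf C)\le b$, and almost surely $\mathsf C$ has only components with $h=0$. If $k<0$, there are no such components. Then $\mathsf C=0$, and we choose $y$ with $\mathcal A(y)\le\mathbb E\mathcal A$.

If $k>0$, choose $y$ with $\mathcal A(y)/(3a)+\M_n(\mathsf C)\le2b$. By (C2), $\mathsf C$ is locally integer rectifiable. Since only $h=0$ occurs, the equation $\partial\mathsf C=0$ shows that $\mathsf C$ is invariant under translations of $x'$. So $\mathsf C=\R^p\times\mathsf C'$ for an integer rectifiable $k$-cycle $\mathsf C'$ of mass at most $2b$. Fill $\mathsf C'$ by a current $\mathsf S''$ of mass at most $c_k(2b)^{1+1/k}$, and take $\mathsf S\triangleq\mathsf S'\pm\R^p\times\mathsf S''$ with the appropriate sign.
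\end{proof}

\begin{theorem}[Isoperimetric inequality]\label{iso}
Every integral cycle $B$ of index $k\ne0$ is the boundary of an integral current $S$ of least mass, and
\[
\M(S)\le\Theta_k(\M(B)).
\]
\end{theorem}

\begin{proof}
As in \eqref{bdry}, there are positive numbers $\epsilon_m\to0$ with $\mathbb E\,\varrho(B^{m,\omega},B)\le\epsilon_m^2$. By Lemma~\ref{freeze}, we can choose $\omega_m$ so that $B^m\triangleq B^{m,\omega_m}$ is a cycle with integer slices and
\[
\M(B^m)+\epsilon_m^{-1}\varrho(B^m,B)\le\M(B)+\epsilon_m .
\]
In particular $\varrho(B^m,B)\to0$. By (C1), Lemma~\ref{cone} and Corollary~\ref{crit}, there are integral currents $T^m=\mathsf S^m\times\R^{G_m}$ with $\partial T^m=B^m$ and $\M(T^m)\le\Theta_k(\M(B)+\epsilon_m)$. Proposition~\ref{select}, applied to a subsequence, gives an integral current with boundary $B$ and mass at most $\Theta_k(\M(B))$. Theorem~\ref{plateau} then gives one of least mass.
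\end{proof}

\begin{remark}
In Wiener space, the constant $\sqrt{\pi/2}$ is optimal in each codimension $h$. Let $B$ be the subspace $\{x_1=\dots=x_h=0\}$, whose mass is $(2\pi)^{-h/2}$. If $\partial S=B$, then almost every $\mathsf S^{h,\omega}$ is a $1$-current in $\R^h$ whose boundary is the unit point mass at $0$. Testing with radial functions and using Lemma~\ref{freeze}(1), we get
\[
\M(S)\ge(2\pi)^{-h/2}\int_0^\infty e^{-r^2/2}\dd r=\sqrt{\pi/2}\;\M(B).
\]
\end{remark}

\begin{example}
By Corollary~\ref{level}, almost every level set of a map in $W^{1,h}(\gamma_\N;\R^h)$ bounds a surface of least Gaussian area.

For an example of infinite codimension, let $\N\setminus G$ be infinite, let $I\subsetneq G$ with $G\setminus I$ finite, and let $f\in\C^1(\R^I;K_I)$. The entire graph $[f,1]$ is a cycle of negative index. This is classical for smooth cylindrical $f$, and \eqref{GG} passes to limits in $\C^1$. The map $f$ may depend on all the variables and have infinite-dimensional range. By Theorem~\ref{iso}, its graph bounds a surface of least area whose dimension and codimension are both infinite.
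\end{example}

\end{document}
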